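# Koszul duality for the quantum queer supergroup via affine $q$-Schur algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Du, Gu, Li and Wan built the quantum queer supergroup from the queer $q$-Schur superalgebras $\mathcal Q_q(n,r)$. They noted the apparent absence of a convolution model and proposed to develop the representation theory at roots of unity. We prove that $\mathcal Q_q(n,r)$ is Koszul dual to a purely even algebra, obtained by convolution on lattice chains and equipped with a central quadratic potential. For all $n,r,q$ and every characteristic other than $2$, the derived category of $\mathcal Q_q(n,r)$ is the category of graded matrix factorizations of this potential. We deduce a derived highest weight theory, with explicit strata and a Hall–Littlewood character formula for the standard objects. Finite generation of cohomology and the Gorenstein property follow. We also prove Steinberg's tensor product theorem at every root of unity.

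## 1. Introduction

**1.1. Schur algebras and the queer supergroup.** Beilinson, Lusztig and MacPherson [BLM] obtained quantum $\mathfrak{gl}_n$ from the $q$-Schur algebras, viewed as convolution algebras on pairs of flags. Du, Gu, Li and Wan [DGLW] obtained Olshanski's quantum queer supergroup $\mathbf U_v(\mathfrak q_n)$ [Ol] from the superalgebras $\mathcal Q_q(n,r)$ of [DW]. No convolution model being known, they computed directly in the Hecke–Clifford superalgebra $\mathcal H^c$. As a further goal they named the representation theory at roots of unity.

That theory cannot simply be copied from $\mathfrak{gl}_n$. The $q$-Schur algebras are quasi-hereditary. At a root of unity, $\mathcal Q_q(n,r)$ in general has infinite global dimension and more simple supermodules than it has generically. We give one construction which supplies both a link with convolution algebras and a replacement for quasi-heredity.

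**1.2. A Dirac operator.** Let $\Bbbk$ be an algebraically closed field with $2\ne0$, and let $q\in\Bbbk^\times$. Let $\mathcal H^+$ be the subalgebra of the affine Hecke algebra of $GL_r$ generated by the finite Hecke algebra $\mathcal H$ and the Bernstein elements $X_1,\dots,X_r$, without their inverses. Our starting point is that the element
$$D=c_1\otimes X_1+\dots+c_r\otimes X_r\in\mathcal H^c\otimes_{\mathcal H}\mathcal H^+$$
commutes with $\mathcal H$. It defines an operator whose square is the central element
$$W=-(X_1^2+\dots+X_r^2).$$

Fix $N\ge\max(n,r)$, and let $\mathcal A$ be the part of the affine $q$-Schur algebra of type $(N,r)$ that corresponds to $\mathcal H^+$ (see 2.2). When $\Bbbk=\mathbb C$ and $q$ is a prime power, $\mathcal A$ is Lusztig's convolution algebra [Lu] on pairs $(L_\bullet,L'_\bullet)$ of periodic lattice chains, restricted to pairs with $L_0\subseteq L_0'$. It is graded by $\dim L_0'/L_0$, and its degree zero part is the algebra of [BLM].

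Let $\mathcal A^{[n]}$ be the quotient of $\mathcal A$ by the weight idempotents $1_\mu$ having a part greater than $n$. Thus $\mathcal A^{[n]}=\mathcal A$ if $n\ge r$.

**1.3. A roadmap.** The argument has five steps.

1. Construct a cell basis of $\mathcal A$.
2. Use $D$ to attach a factorization of $W$ to each supermodule, and show that projective supermodules give tensor products of exterior powers.
3. Prove that this functor is a derived equivalence.
4. Transport the cells of $\mathcal A$ through the equivalence.
5. Split off Frobenius twists from the simple supermodules.

Put $[\![m]\!]_q=1+q+\dots+q^{m-1}$. Let $e$ be the least positive integer with $[\![e]\!]_{q^2}=0$, or $\infty$ if there is none. If $e<\infty$, let $\ell\in\{e,2e\}$ be the least positive multiple of $e$ with $q^\ell=1$.

A partition is *$e$-strict* if each repeated part is divisible by $e$. Let $\mathcal P_e(n,r)$ be the set of $e$-strict partitions of $r$ with at most $n$ parts. Let $h(\lambda)$ be the number of parts of $\lambda$ not divisible by $e$. An $e$-strict partition is *restricted* if $\lambda_i-\lambda_{i+1}\le\ell$ for all $i$, with strict inequality when $e\mid\lambda_i$.

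For any partition $\lambda$, take one variable $z_c$ for each part $\lambda_c$. Let $R_\lambda\subseteq\Bbbk[z_1,z_2,\dots]$ be the ring of polynomials symmetric in the variables belonging to equal parts, and put
$$W_\lambda=-\sum_c[\![\lambda_c]\!]_{q^{-2}}\,z_c^2 .$$

We write $\mathrm{MF}$ for the triangulated category of graded matrix factorizations (see 2.4), and $D^b$ for the bounded derived category of finite-dimensional supermodules. In both, $\Pi$ is the parity change and
$$\mathrm{Hom}^i(F,F')=\mathrm{Hom}(F,F'[i])\oplus\mathrm{Hom}(F,\Pi F'[i]).$$
To *generate* means to generate under shifts, cones and $\Pi$.

**1.4. Main Theorem.** *Let $n,r\ge1$ and $q\in\Bbbk^\times$ be arbitrary.*

**(1) Koszul duality.** *There is a triangulated equivalence*
$$D^b(\mathcal Q_q(n,r))\simeq \mathrm{MF}(\mathcal A^{[n]},W).$$
*It sends the projective supermodule $1_\nu\mathcal Q_q(n,r)$ to the product of quantum exterior powers $\bigwedge^\nu=\bigwedge^{\nu_1}\Bbbk^N\otimes\dots\otimes\bigwedge^{\nu_n}\Bbbk^N$. In particular, for $\bigwedge=\bigoplus_{\nu\in\Lambda(n,r)}\bigwedge^\nu$,*
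$$\mathrm{Hom}^0({\textstyle\bigwedge},{\textstyle\bigwedge})\cong\mathcal Q_q(n,r),\qquad \mathrm{Hom}^i({\textstyle\bigwedge},{\textstyle\bigwedge})=0\quad(i\ne0).$$

**(2) Highest weight theory.** *The category $D^b(\mathcal Q_q(n,r))$ is generated by objects $\Delta(\lambda)$, $\lambda\in\mathcal P_e(n,r)$, with the following properties.*

- *$\mathrm{Hom}^*(\Delta(\lambda),\Delta(\nu))=0$ unless $\lambda\le\nu$, and $\Delta(\lambda)$ generates a category equivalent to $\mathrm{MF}(R_\lambda,W_\lambda)$.*
- *$H^i\Delta(\lambda)=0$ for $i>0$, and $H^0\Delta(\lambda)$ has a simple head $L(\lambda)$ of highest weight $\lambda$. Up to parity, these are all the simple supermodules.*
- *With $P_\lambda$ the Hall–Littlewood polynomial,*
$$\sum_i(-1)^i\operatorname{ch}H^i\Delta(\lambda)=2^{\lceil h(\lambda)/2\rceil}P_\lambda(\mathbf x_1,\dots,\mathbf x_n;-1).$$

**(3) Cohomology.** *For finite-dimensional supermodules $L,L'$, the space $\mathrm{Ext}^*(L,L')$ is a finitely generated graded module over $\Bbbk[X_1,\dots,X_r]^{\mathfrak S_r}$. The largest Krull dimension of such a module equals the largest number of parts divisible by $e$ in a member of $\mathcal P_e(n,r)$. The superalgebra $\mathcal Q_q(n,r)$ has finite injective dimension over itself on both sides.*

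**(4) Tensor product theorem.** *Suppose $e<\infty$. Every polynomial $GL_n$-module $M$ of degree $m$ has a Frobenius twist $M^{[1]}$, which is a $\mathcal Q_q(n,\ell m)$-supermodule. Write $\lambda\in\mathcal P_e(n,r)$ as $\lambda^0+\ell\mu$, with $\lambda^0$ restricted and $\mu$ a partition. Then, up to parity,*
$$L(\lambda)\cong L(\lambda^0)\otimes L_{GL_n}(\mu)^{[1]}.$$

**1.5. Remarks on earlier work.** The correspondence between Clifford modules and factorizations of a quadric is due to Buchweitz, Eisenbud and Herzog [BEH]. For $q=1$, $n\ge r$ and characteristic zero, part (1) reduces to its $\mathfrak S_r$-equivariant form. That reduction is not available for general $q$ or in characteristic $p\le r$. Dirac operators for degenerate affine algebras appear in [BCT, Ch]. Ciubotaru and He [CH] relate spin characters of Weyl groups to Green polynomials at $-1$.

For $q=1$, the classification of simple supermodules and part (4) are due to Brundan and Kleshchev [BK1, BK2]. Brundan [Br] studies Euler characters on flag superschemes in that setting. Simple $\mathcal H^c$-supermodules were classified in [BK3, Ts], and for all $q$ by Mori [Mo], who filters the category of permutation supermodules by Clifford cells. So we do not claim the labelling of the simple supermodules as new. The new content of (2) is the determination of the strata with all their higher extensions, and the standard objects.

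Fu and Sun [FS] recently constructed quantum Frobenius morphisms for queer Schur superalgebras from presentations. We give a short independent construction in the form we need. Our proof of (4) adapts an idea of Touzé [To] for $GL_n$.

Cell structures in which the $X_i$ are invertible are known; see [BN, KX, DY]. We need one at $X=0$. For $q=1$ in characteristic zero, the corresponding filtration and its relation to the $q$-Whittaker Cauchy identity are due to Feigin, Khoroshkin and Makedonskyi [FKM]. Our basis is indexed by the patterns of Chari and Loktev [CL].

**1.6. Consequences and limits.** Take $q=v^2$ generic. Together with [DGLW], part (1) constructs $\mathbf U_v(\mathfrak q_n)$ from lattice convolution algebras and one central element, with no odd generator put in by hand. For example, $\mathcal A^{[1]}$ is Morita equivalent to $\Bbbk[z]$ with potential $-[\![r]\!]_{q^{-2}}z^2$. This accounts for the $v^2$-integer in Olshanski's relation for $\mathsf K_{\bar i}^2$.

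Part (3) shows that $\mathcal Q_q(n,r)$ has finite global dimension exactly when no member of $\mathcal P_e(n,r)$ has a part divisible by $e$. At $q=1$, all results apply to polynomial representations of the supergroup $Q(n)$ in odd characteristic.

We do not compute the characters of the restricted simple supermodules. The objects $\Delta(\lambda)$ are complexes, and we do not assert that they are concentrated in degree zero.

**1.7. Organization.** Section 2 collects the background. Sections 3–7 carry out the five steps for $\mathcal Q_q(N,r)$. Section 8 passes from $N$ to $n$ and completes the proof.

**1.8. Some notation.** $\Lambda(n,r)$ is the set of compositions of $r$ with $n$ entries, and a *part* is a nonzero entry. The conjugate of a partition $\lambda$ is $\lambda'$. Compositions are compared in the dominance order after sorting. We put $[k]=\{1,\dots,k\}$.

For symmetric functions we follow [Ma]. We write $\mathsf e_k,\mathsf h_k$ for the elementary and complete functions, $\omega$ for the involution exchanging them, and square brackets for plethystic substitution. If $m_k$ is the multiplicity of $k$ in $\lambda$, then $b_\lambda(t)=\prod_k\prod_{i=1}^{m_k}(1-t^i)$. The Hilbert series of $R_\lambda$ is $1/b_\lambda(t)$.

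## 2. Preliminaries

**2.1. Three Hecke algebras.** The algebra $\mathcal H$ has generators $T_1,\dots,T_{r-1}$, the braid relations, and $(T_a-q)(T_a+1)=0$. To obtain $\mathcal H^c$, adjoin odd anticommuting elements $c_1,\dots,c_r$ with $c_i^2=-1$. To obtain $\mathcal H^+$, adjoin commuting elements $X_1,\dots,X_r$ of degree one. In both cases $T_a$ commutes with the new generators of index $i\ne a,a+1$, and
$$T_ac_a=c_{a+1}T_a,\qquad T_ac_{a+1}=c_aT_a-(q-1)(c_a-c_{a+1}),\tag{2.1}$$
$$T_aX_a=X_{a+1}T_a-(q-1)X_{a+1},\qquad T_aX_{a+1}=X_aT_a+(q-1)X_{a+1}.\tag{2.2}$$
In particular $T_aX_aT_a=qX_{a+1}$.

The ordered products $c_I$, for $I\subseteq[r]$, form a basis of $\mathcal H^c$ over $\mathcal H$ on either side. The monomials in the $X_i$ do the same for $\mathcal H^+$. The ring $Z=\Bbbk[X]^{\mathfrak S_r}$ is central in $\mathcal H^+$.

Let $\#$ be the automorphism $T_a\mapsto q-1-T_a$ of $\mathcal H$. From (2.1),
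$$T_ac_ac_{a+1}=c_ac_{a+1}T_a^\#-(q-1).\tag{2.3}$$
Filter $\mathcal H^c$ by the *Clifford degree* $|I|$. Define $\tau:\mathcal H^c\to\mathcal H$ by $g\equiv c_{[r]}\tau(g)$ modulo lower Clifford degree. Then $\tau(hgh')=h^\#\tau(g)h'$ for $h,h'\in\mathcal H$. Multiplying by a complementary $c_I$ shows that
$$\ker\tau\text{ contains no nonzero left or right ideal.}\tag{2.4}$$

For a composition $\nu$, let $\mathcal H_\nu$ be the parabolic subalgebra, and put
$$x_\nu=\sum_{\sigma\in\mathfrak S_\nu}T_\sigma,\qquad y_\nu=\sum_{\sigma\in\mathfrak S_\nu}(-q)^{-l(\sigma)}T_\sigma .$$
The element $x_\nu^\#$ is a nonzero multiple of $y_\nu$. A vector is *$\mathcal H_\nu$-invariant* if every $T_a\in\mathcal H_\nu$ acts on it by $q$.

**2.2. Three Schur algebras.** Let $U$ have basis $u_i$ for integers $i\le N$, with $\deg u_i=\lfloor (N-i)/N\rfloor$. Its degree zero part is $V=\Bbbk^N$. Put $\pi=X_1T_1\cdots T_{r-1}$. The usual action on affine tensor space (cf. [Gr]) makes $U^{\otimes r}$ an $\mathcal H^+$-module:
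$$T_au_{\mathbf i}=\begin{cases}u_{s_a\mathbf i}&i_a<i_{a+1},\\ qu_{\mathbf i}&i_a=i_{a+1},\\ qu_{s_a\mathbf i}+(q-1)u_{\mathbf i}&i_a>i_{a+1},\end{cases}\qquad \pi u_{(i_1,\dots,i_r)}=u_{(i_r-N,i_1,\dots,i_{r-1})}.$$
The rearrangements of a given $\mathbf i$ span a copy of $\mathcal Hx_\nu$, where $\nu$ lists the multiplicities in $\mathbf i$. Set
$$\mathbb T=V^{\otimes r}=\bigoplus_{\nu\in\Lambda(N,r)}\mathcal Hx_\nu,\qquad \mathbb T^c=\mathcal H^c\otimes_{\mathcal H}\mathbb T,\qquad \mathbb T^+=\mathcal H^+\otimes_{\mathcal H}\mathbb T .$$
The natural map $\mathbb T^+\to U^{\otimes r}$ is onto, and the Hilbert series agree. We identify these two modules.

Writing endomorphisms on the right, define
$$\mathcal S=\mathrm{End}_{\mathcal H}(\mathbb T),\qquad \mathcal Q=\mathrm{End}_{\mathcal H^c}(\mathbb T^c),\qquad \mathcal A=\mathrm{End}_{\mathcal H^+}(\mathbb T^+).$$
Then $\mathcal S=\mathcal A_0$ is a subalgebra of $\mathcal Q$. It contains the weight idempotents $1_\nu$, and permuting $\nu$ gives an equivalent idempotent. We have $1_\lambda\mathcal Q1_\mu=x_\lambda\mathcal H^c\cap\mathcal H^cx_\mu$, with product $(gx_\mu)*(x_\mu g')=gx_\mu g'$, and likewise for $\mathcal A$. In particular $\mathcal A$ is finite over $Z$.

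The superalgebra $\mathcal Q$ is $\mathcal Q_q(N,r)$, and $\mathcal Q_q(n,r)=\varepsilon_n\mathcal Q\varepsilon_n$ with $\varepsilon_n=\sum_{\nu\in\Lambda(n,r)}1_\nu$. By the basis theorem [DW, Theorem 5.3],
$$\dim 1_\lambda\mathcal Q1_\mu=\sum_A2^{\#\{(i,j)\,:\,a_{ij}\ne0\}},\tag{2.5}$$
where $A$ runs over the matrices over $\mathbb N$ with row sums $\lambda$ and column sums $\mu$.

The space $1_\lambda\mathcal A$ consists of the $\mathcal H_\lambda$-invariants of $U^{\otimes r}$. Hence
$$\sum_{\lambda,\mu}\dim_t(1_\lambda\mathcal A1_\mu)\,\mathbf x^\lambda\mathbf y^\mu=\mathsf h_r[\mathbf{xy}/(1-t)].\tag{2.6}$$
Modules over these three algebras are right modules unless stated otherwise.

**2.3. Facts about $\mathcal S$.** Let $\bigwedge^\nu=y_\nu V^{\otimes r}$. Let $\Gamma^mV\subseteq V^{\otimes m}$ be the divided power, that is, the space of invariants. We use the following results from [Do].

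- (a) The algebra $\mathcal S$ is quasi-hereditary. For a partition $\nu$, the module $\bigwedge^\nu$ is tilting, has character $\mathsf e_\nu$, and has highest weight $\nu'$ with multiplicity one. The summands of these modules generate the bounded derived category.
- (b) Tensor products of exterior and divided powers have Weyl filtrations. If $M$ has a Weyl filtration, then $\mathrm{Ext}^{>0}_{\mathcal S}(M,\bigwedge^\nu)=0$ and $\dim\mathrm{Hom}_{\mathcal S}(M,\bigwedge^\nu)=\langle\operatorname{ch}M,\mathsf e_\nu\rangle$.
- (c) Suppose $e<\infty$ and $r=\ell m$. There is a surjection $\mathrm{Fr}$ from $\mathcal S$ onto the classical Schur algebra $S(N,m)$, compatible with tensor products. It sends $1_{\ell\nu}$ to $1_\nu$ and kills the other weight idempotents.

In (c), $\mathrm{Fr}$ is the quantum Frobenius map if $q\neq\pm1$, the ordinary one if $q=1$, and their composite if $q=-1$.

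**2.4. Factorizations.** Let $\mathcal B$ be a nonnegatively graded algebra of finite global dimension. Assume it is finite over a positively graded polynomial ring $Z$ acting centrally, and let $W\in Z_2$.

A *factorization* is a finitely generated graded module $F=F_{\bar0}\oplus F_{\bar1}$ with an odd $\mathcal B$-linear map $d$ of degree one such that $d^2=W$. The shift $[1]$ shifts the grading, changes the parity and negates $d$. The category $\mathrm{MF}(\mathcal B,W)$ is the quotient of the homotopy category by the totalizations of short exact sequences. Any $\mathcal B_0$-module of finite dimension is a factorization with $d=0$.

We use two standard facts [Po, §3]. Every factorization has a finite resolution by factorizations that are projective over $\mathcal B$. Morphisms in $\mathrm{MF}$ out of a projective factorization are homotopy classes of maps. Thus $\mathrm{MF}$ is the usual homotopy category of graded matrix factorizations.

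**Lemma 2.5.** *Let $F,F'$ be factorizations.*

1. *There is a convergent spectral sequence of graded $Z$-modules $\mathrm{Ext}^\bullet_{\mathcal B}(F,F')\Rightarrow\mathrm{Hom}^*(F,F')$. A class of internal degree $m$ in $\mathrm{Ext}^j$ has degree $j+m$, and all differentials have degree one. So $\mathrm{Hom}^*(F,F')$ is finitely generated over $Z$, and is finite-dimensional if $F$ or $F'$ is.*
2. *Suppose $F$ has a finite filtration by homogeneous submodules $F^{\le k}$ with $dF^{\le k}\subseteq F^{\le k+1}$. If the induced complex $\operatorname{gr}F$ is exact, then $F=0$ in $\mathrm{MF}$.*
3. *If $\mathrm{Hom}^*(M,F)=0$ for all finite-dimensional $\mathcal B_0$-modules $M$, then $F=0$ in $\mathrm{MF}$.*

*Proof.* (1) Apply $\mathrm{Hom}_{\mathcal B}(-,F')$ to a finite projective resolution of $F$, and use the resulting double complex.

(2) The submodules $G^k=F^{\le k}+dF^{\le k}$ are stable under $d$. Put $M=F^{\le k}/G^{k-1}$. By exactness, $d$ maps $M$ isomorphically onto $G^k/F^{\le k}$. Hence $G^k/G^{k-1}=M\oplus dM$ with $d:M\to dM$ bijective. This factorization is contractible.

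(3) Filtering by degree shows that $\mathrm{Hom}^*(M,F)=0$ for every finite-dimensional factorization $M$. Let $\theta_1,\dots,\theta_s$ be the generators of $Z$. Put $F^{(0)}=F$, and let $F^{(j)}$ be the cone of multiplication by $\theta_j$ on $F^{(j-1)}$. Then $F^{(s)}$ is the totalization of a Koszul complex with finite-dimensional homology, so $\mathrm{Hom}^*(F^{(s)},F)=0$.

If $\mathrm{Hom}^*(F^{(j)},F)=0$, then $\theta_j$ acts bijectively on $\mathrm{Hom}^*(F^{(j-1)},F)$. This graded space is bounded below, so it vanishes. By induction $\mathrm{Hom}^*(F,F)=0$. ∎

## 3. A cell basis for $\mathcal A$

We construct elements of $\mathcal A$ that act independently on generic modules, and then count them.

Let $\Psi_\mu(\mathbf x;t)$ be the Macdonald polynomial $P_\mu(\mathbf x;t,0)$. In this section $\mu=\lambda'$. The branching rule, Cauchy identity and duality [Ma, VI, (7.13′), (4.13), (5.1)] specialize to
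$$\Psi_\mu(\mathbf x_1,\dots,\mathbf x_m;t)=\sum_\kappa\prod_{i<m}\begin{bmatrix}\mu_i-\mu_{i+1}\\ \mu_i-\kappa_i\end{bmatrix}_t\Psi_\kappa(\mathbf x_1,\dots,\mathbf x_{m-1};t)\,\mathbf x_m^{|\mu|-|\kappa|},\tag{3.1}$$
$$\sum_{\mu\vdash r}\frac{\Psi_\mu(\mathbf x;t)\Psi_\mu(\mathbf y;t)}{b_{\lambda}(t)}=\mathsf h_r[\mathbf{xy}/(1-t)],\tag{3.2}$$
$$\omega\Psi_\mu[\mathbf x(1-t);t]=b_\lambda(t)P_\lambda(\mathbf x;t).\tag{3.3}$$
In (3.1), $\kappa=(\kappa_1,\dots,\kappa_{m-1})$ satisfies $\mu_i\ge\kappa_i\ge\mu_{i+1}$.

Let $K=\Bbbk(z_1,z_2,\dots)$. Consider the one-dimensional $K$-representation of the parabolic subalgebra of $\mathcal H^+$ of type $\lambda$ in which each $T_a$ acts by $-1$ and the $X$'s of the $c$-th block act by $z_c,z_cq^{-1},z_cq^{-2},\dots$. Let $M_\lambda$ be the induced module.

The weights of $M_\lambda$ are the shuffles of these strings, and they are distinct. So there is an eigenbasis $m_{\mathbf w}$ indexed by the words containing each $c$ exactly $\lambda_c$ times. If $w_a=c$ has $k$ earlier occurrences in $\mathbf w$, then $X_am_{\mathbf w}=z_cq^{-k}m_{\mathbf w}$. Moreover
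$$T_am_{\mathbf w}=-m_{\mathbf w}\ \text{ if }w_a=w_{a+1},\qquad T_am_{\mathbf w}\in Km_{\mathbf w}+K^\times m_{s_a\mathbf w}\ \text{ otherwise.}\tag{3.4}$$
Indeed, the span of $m_{\mathbf w}$ and $m_{s_a\mathbf w}$ is an eigenspace of $\Bbbk[X]^{s_a}$, hence is $T_a$-stable. In the first case the eigenvalue is read off from the leading term $T_\sigma\otimes1$ of $m_{\mathbf w}$, since $T_aT_\sigma=T_\sigma T_b$ with $T_b\in\mathcal H_\lambda$. In the second case $m_{\mathbf w}$ is not an eigenvector of $T_a$, as that would force $X_{a+1}=q^{\pm1}X_a$ on it.

The space $\mathcal G_\mu=\bigoplus_\nu x_\nu M_\lambda$ is a left $\mathcal A$-module, with $g\in 1_\kappa\mathcal A1_\nu$ acting by $x_\nu m\mapsto gm$. Call the indices $c$ *columns*. An *$m$-filling* is a sequence $C=(C_1,\dots,C_m)$ of sets of columns in which each $c$ occurs $\lambda_c$ times. Its weight $(|C_1|,\dots,|C_m|)$ is $\le\mu$. The *highest* filling, $C_i=\{c:\lambda_c\ge i\}$, is the only one of weight $\mu$.

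**Lemma 3.1.** *The module $\mathcal G_\mu$ has a $K$-basis $\xi_C$ indexed by $N$-fillings. For $i<N$ and a homogeneous symmetric polynomial $f$ in $b$ variables, there is $\mathsf F_i(b,f)\in\mathcal A$ of degree $\deg f$ such that*
$$\mathsf F_i(b,f)\,\xi_C=\sum_{B\subseteq C_i\setminus C_{i+1},\ |B|=b}\alpha_{i,C,B}\,f(\zeta_c:c\in B)\,\xi_{C^B}.\tag{3.5}$$
*Here $C^B$ is obtained by moving $B$ from $C_i$ to $C_{i+1}$, $\zeta_c=z_cq^{-\#\{j<i\,:\,c\in C_j\}}$, and the $\alpha_{i,C,B}\in K^\times$ are independent of $f$. There are also elements $\mathsf E_i(b,f)$ of degree $\deg f$ whose transposed matrices have the form (3.5).*

*Proof.* By (3.4), the span of an $\mathfrak S_\nu$-orbit of words is generated over $\mathcal H_\nu$ by any one of its $m_{\mathbf w}$. If some block contains a repeated letter, choose $\mathbf w$ with two equal letters adjacent in that block. Then $x_\nu m_{\mathbf w}=0$, so $x_\nu$ kills the span.

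Otherwise the orbit is a filling $C$, and $x_\nu$ maps its span onto $Kx_\nu m_{\mathbf w}$. By (3.4), $x_\nu m_{\mathbf w}$ has a nonzero coefficient at the word obtained by reversing each block of $\mathbf w$. Since $\mathbf w$ is arbitrary in the orbit, all the $x_\nu m_{\mathbf w}$ are nonzero multiples of one vector $\xi_C$, whose coefficients on the orbit are all nonzero.

Let $\tilde\nu$ refine $\nu$. The *split* $x_\nu M_\lambda\subseteq x_{\tilde\nu}M_\lambda$ sends $\xi_C$ to a combination of all refinements of $C$, with nonzero coefficients. The *merge* $x_{\tilde\nu}m\mapsto x_\nu m$ sends a basis vector to a nonzero multiple of the merged one if the merged sets are disjoint, and to zero otherwise.

Define $\mathsf F_i(b,f)$ by splitting $\nu_i$ into $(\nu_i-b,b)$, multiplying by $f$ in the $X$'s of the block of size $b$, and merging that block with $\nu_{i+1}$. Define $\mathsf E_i(b,f)$ in the same way in the opposite direction. ∎

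Write $\xi$ for the basis vector of the highest filling.

**Lemma 3.2.** *Let $\mu$ be a partition with at most $m$ parts. There is a finite set $\mathcal Y_m(\mu)$ of $\Bbbk$-linear combinations of words in the symbols $\mathsf F_i(b,f)$, $i<m$, with the following properties.*

1. *Each $Y$ is homogeneous and carries $\mu$ to a single weight $\operatorname{wt}Y$. We have $\sum_Y\mathbf x^{\operatorname{wt}Y}t^{\deg Y}=\Psi_\mu(\mathbf x_1,\dots,\mathbf x_m;t)$. The only $Y$ of weight $\mu$ is the empty word.*
2. *Let $(\lambda_c)$ be any rearrangement of $\mu'$, with zeros allowed. Let the symbols act on the $K$-span of the $m$-fillings by (3.5), with any nonzero constants $\alpha$. Then the vectors $Y\xi$ form a basis.*

*Proof.* We use induction on $m$, the case $m=1$ being trivial.

For a set $A$ of columns, let $\mathcal G^A$ be the span of the fillings with $C_m=A$, and assume it is nonzero. Put $A_i=\{c\in A:\lambda_c=i\}$ and $\kappa(A)_i=\mu_i-|A_i|$. The operators with $i<m-1$ preserve $\mathcal G^A$. They act on it as on the $(m-1)$-fillings for the partition $\kappa(A)$. Let $\xi^A$ be its highest vector.

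Fix $\kappa$ as in (3.1). Put $a_i=\mu_i-\kappa_i$ and $b_i=a_1+\dots+a_i$, and consider
$$\mathsf F_{m-1}(b_{m-1},f_{m-1})\cdots\mathsf F_1(b_1,f_1)\,\xi ,\tag{3.6}$$
omitting the factors with $b_i=0$. This vector has weight $(\kappa,|\mu|-|\kappa|)$. It therefore lies in
$$\sum_{\kappa(A)=\kappa}K\xi^A+\sum_{\kappa(A)>\kappa}\mathcal G^A .$$
If $\kappa(A)=\kappa$, exactly one sequence of moves leads from $\xi$ to $\xi^A$. At step $i$ it moves $B_i=A_1\cup\dots\cup A_i$. So the coefficient of $\xi^A$ is
$$\alpha_A\prod_{i<m}f_i(\zeta_c:c\in B_i),\qquad \zeta_c=z_cq^{1-\lambda_c},$$
where $\alpha_A\ne0$ is independent of the $f_i$.

The symmetric polynomials in the nested sets $B_i$ generate those in the separate sets $A_i$, as one sees by dividing the generating series of the elementary symmetric polynomials. Let $\rho=(\rho^1,\dots,\rho^{m-1})$, with $\rho^i$ a partition in the rectangle of $a_i$ rows and $\kappa_i-\mu_{i+1}$ columns. Then some combination $\mathsf G_{\kappa,\rho}$ of the words in (3.6), of degree $\sum_i|\rho^i|$, has coefficient $\alpha_A\prod_is_{\rho^i}(\zeta_c:c\in A_i)$ at $\xi^A$.

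These coefficients form a square matrix indexed by $\rho$ and $A$. Up to nonzero factors depending only on $A$, it is a tensor product of exterior powers of Vandermonde matrices. So it is invertible.

Let $\mathcal Y_m(\mu)$ consist of the products $Y\mathsf G_{\kappa,\rho}$ with $Y\in\mathcal Y_{m-1}(\kappa)$. Induction and triangularity in $\kappa$ give (2), and (3.1) gives (1). ∎

A set $\Omega$ of partitions of $r$ is a *lower set* if it is closed downwards. For such a set, let $\mathcal A_\Omega$ be the quotient of $\mathcal A$ by the idempotents $1_\kappa$ of the partitions $\kappa\notin\Omega$.

**Theorem 3.3.** *Let $\Omega$ be a lower set, and let $\mu=\lambda'$ be maximal in it.*

1. *$1_\mu\mathcal A_\Omega1_\mu\cong R_\lambda$, and $W$ corresponds to $W_\lambda$.*
2. *$\mathcal A_\Omega1_\mu$ and $1_\mu\mathcal A_\Omega$ are free over $R_\lambda$, on bases of graded character $\Psi_\mu(\mathbf x;t)$. They are independent of $\Omega$.*
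3. *Multiplication gives $\mathcal A_\Omega1_\mu\otimes_{R_\lambda}1_\mu\mathcal A_\Omega\cong\mathcal A_\Omega1_\mu\mathcal A_\Omega$.*
4. *$\mathcal A_\Omega$ has finite global dimension, and Ext groups between $\mathcal A_\Omega$-modules are the same over $\mathcal A_\Omega$ and over $\mathcal A$.*

*Proof.* An element $fx_\mu$, with $f\in\Bbbk[X]^{\mathfrak S_\mu}$, acts on $\xi$ by evaluating the $i$-th block of variables at $\{z_cq^{1-i}:\lambda_c\ge i\}$. These scalars exhaust $R_\lambda$. Choose a homogeneous basis $\{g\}$ of $R_\lambda$ and homogeneous lifts $\tilde g\in1_\mu\mathcal A1_\mu$.

For $Y\in\mathcal Y_N(\mu)$, obtain $Y^\vee$ by reversing words and replacing $\mathsf F$ by $\mathsf E$. Consider the elements
$$Y\,\tilde g\,Y_1^\vee\qquad(Y,Y_1\in\mathcal Y_N(\mu)),\tag{3.7}$$
and call $\mu$ their *label*. Apply Lemma 3.2 to $\mathcal G_\mu$ and to its dual. It shows that $Y\tilde gY_1^\vee$ acts on $\mathcal G_\mu$ as $g$ times a matrix unit, relative to two $K$-bases. So the elements with label $\mu$ act $\Bbbk$-linearly independently there. An element with label $\kappa$ kills $\mathcal G_\mu$ unless $\kappa\le\mu$.

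Taking a minimal label in a putative relation, we conclude that the elements with labels in $\Omega$ act independently on $\bigoplus_{\kappa\in\Omega}\mathcal G_\kappa$. By (2.6) and (3.2), the elements (3.7) for all labels form a basis of $\mathcal A$.

The kernel of $\mathcal A\to\mathcal A_\Omega$ contains the basis elements with labels outside $\Omega$, and it kills $\bigoplus_{\kappa\in\Omega}\mathcal G_\kappa$. Hence it is spanned by those elements. Apply this to both $\Omega$ and $\Omega\setminus\{\mu\}$. It follows that $J=\mathcal A_\Omega1_\mu\mathcal A_\Omega$ has as basis the elements with label $\mu$. This gives (1)–(3), the isomorphism in (1) being the action on $\xi$.

By (2) and (3), $J$ is a sum of shifts of $1_\mu\mathcal A_\Omega$. So $J$ is projective and has no nonzero map to an $\mathcal A_\Omega/J$-module. Hence passing to $\mathcal A_\Omega/J$ preserves Ext groups. For any module $M$, the map $M1_\mu\otimes_{R_\lambda}1_\mu\mathcal A_\Omega\to M$ has source of projective dimension at most $\dim R_\lambda$. Its kernel and cokernel are killed by $J$. Induction proves (4). ∎

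In particular, 2.4 applies to $\mathcal A$ and to every $\mathcal A_\Omega$.

## 4. The Dirac operator and a Koszul resolution

**Lemma 4.1.** *The element $D=\sum_ic_i\otimes X_i\in\mathcal H^c\otimes_{\mathcal H}\mathcal H^+$ commutes with $\mathcal H$.*

*Proof.* It suffices to take $r=2$ and $T=T_1$. By (2.1) and (2.2),
$$\begin{aligned}T(c_1\otimes X_1)&=c_2\otimes X_2T-(q-1)\,c_2\otimes X_2,\\ T(c_2\otimes X_2)&=c_1\otimes X_1T+(q-1)\,c_1\otimes X_2-(q-1)(c_1-c_2)\otimes X_2 .\end{aligned}$$
The sum is $DT$. ∎

Consequently
$$d(g\otimes u)=\sum_igc_i\otimes X_iu$$
is a well-defined operator on $\mathcal H^c\otimes_{\mathcal H}\mathbb T^+$. It is odd of degree one, commutes with $\mathcal H^c$ and with $\mathcal A$, and satisfies $d^2=W$.

Since $N\ge r$, the $\mathcal H$-module $\mathbb T^+$ is a direct sum of summands of $\mathbb T$. Therefore $\mathcal A$ is projective as a left $\mathcal S$-module, and
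$$\mathcal Q\otimes_{\mathcal S}\mathcal A\cong\mathrm{Hom}_{\mathcal H^c}(\mathbb T^c,\mathcal H^c\otimes_{\mathcal H}\mathbb T^+).$$
So $d$ is an endomorphism of the $(\mathcal Q,\mathcal A)$-bimodule $\mathcal Q\otimes_{\mathcal S}\mathcal A$. For a supermodule $L$ we obtain a factorization
$$\Phi(L)=L\otimes_{\mathcal Q}(\mathcal Q\otimes_{\mathcal S}\mathcal A)=L\otimes_{\mathcal S}\mathcal A .$$
The functor $\Phi$ is exact and commutes with $\Pi$. Totalization extends it to a triangulated functor
$$\Phi:D^b(\mathcal Q)\longrightarrow\mathrm{MF}(\mathcal A,W).$$

The factorization $\Phi(1_\nu\mathcal Q)$ is the space of $\mathcal H_\nu$-invariants in $\mathcal H^c\otimes_{\mathcal H}\mathbb T^+$. Its part of degree zero is $1_\nu\mathcal Q$. We give $\bigwedge^\nu$ the parity of $r$.

**Proposition 4.2.** *Let $\nu\in\Lambda(N,r)$.*

1. *Taking the coefficient of $c_{[r]}$ in degree zero gives an isomorphism $\Phi(1_\nu\mathcal Q)\to\bigwedge^\nu$ in $\mathrm{MF}(\mathcal A,W)$.*
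2. *As an $\mathcal S$-module, $1_\nu\mathcal Q$ is filtered by the modules $\bigotimes_j(\bigwedge^{k_j}V\otimes\Gamma^{\nu_j-k_j}V)$, $0\le k_j\le\nu_j$, each occurring once.*
3. *$\mathcal Q=\mathcal S+\sum_\kappa\mathcal Q1_\kappa\mathcal Q$, where $\kappa$ runs over the compositions having a part equal to $1$.*

*Proof.* First take $\nu=(r)$, and filter $F=\Phi(1_\nu\mathcal Q)$ by Clifford degree.

Let $A$ be a set of $k$ integers $\le N$, and let $B$ be a multiset of $r-k$ such integers. Let $u_A$ be the increasing tensor, and put $\eta_A=y_{(k)}u_A$. Let $\gamma_B$ be the sum of the $u_{\mathbf i}$ over the distinct orderings of $B$; it is invariant. Set
$$\beta_{A,B}=\sum_\sigma T_\sigma\,x_{(k)}\,(c_{[k]}\otimes u_A\otimes\gamma_B),\tag{4.1}$$
where $\sigma$ runs over the shortest representatives of $\mathfrak S_r/\mathfrak S_{(k,r-k)}$. This is the relative trace of an $\mathcal H_{(k,r-k)}$-invariant vector, so it lies in $F$.

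By (2.1), $T_\sigma c_{[k]}=c_{\sigma[k]}T_\sigma$. By (2.3), the leading term of (4.1) is then a nonzero multiple of
$$\sum_\sigma c_{\sigma[k]}\otimes T_\sigma m,\qquad m=\eta_A\otimes\gamma_B .\tag{4.2}$$
These leading terms are linearly independent. A multiset with $s$ distinct elements can be written as $A+B$ in $2^s$ ways. By (2.5), this is the dimension of the corresponding summand of $F$. So the $\beta_{A,B}$ form a basis of $F$. Taking the coefficient of $c_{[k]}$ identifies $\operatorname{gr}_kF$ with the span of the $\eta_A\otimes\gamma_B$.

We compute the map $\partial:\operatorname{gr}_kF\to\operatorname{gr}_{k+1}F$ induced by $d$. The set $[k+1]\setminus\{i\}$ corresponds to $T_\sigma=T_i\cdots T_k$. So applying $d$ to (4.2) and taking the coefficient of $c_{[k+1]}$ gives
$$\partial m=\sum_{i=1}^{k+1}(-1)^{k+1-i}X_iT_i\cdots T_k\,m .$$
We have
$$X_iT_i\cdots T_k=q^{1-i}\,T_{i-1}\cdots T_1\,\pi\,T_{r-1}^{-1}\cdots T_{k+1}^{-1},$$
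and each of the inverses acts on $m$ by $q^{-1}$. Up to a nonzero scalar depending only on $k$, it follows that
$$\partial m=\sum_{i=1}^{k+1}(-q)^{1-i}T_{i-1}\cdots T_1\,\pi m=\sum_{j}y_{(k+1)}(u_{j-N}\otimes u_A)\otimes\gamma_{B-\{j\}},$$
where $j$ runs over the distinct elements of $B$. The first tensor factor is $\pm\eta_{A\cup\{j-N\}}$ if $j-N\notin A$, and is zero otherwise.

Thus $\partial$ preserves the multiset consisting of $A$ and the numbers $j-N$ for $j\in B$. Fix this multiset, and let $I$ be the set of its nonpositive elements. The corresponding basis vectors are indexed by the subsets $A\cap I$ of $I$. They form a cube complex in which every edge has a nonzero coefficient.

If $I\ne\emptyset$, this complex is the cone of an isomorphism, hence exact. If $I=\emptyset$, it is a single vector $\eta_A$ with $A\subseteq[N]$ and $k=r$. So the cohomology of $\operatorname{gr}F$ is $\bigwedge^rV$, in Clifford degree $r$ and internal degree zero.

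Now let $\nu$ be arbitrary. Write $\mathcal H^c\otimes_{\mathcal H}\mathbb T^+=\bigoplus_I c_I\otimes\Bbbk[X]\otimes V^{\otimes r}$. As a filtered $\mathcal H_\nu$-module with the operator $d$, this is the super tensor product of the same objects in ranks $\nu_1,\nu_2,\dots$. By the Künneth formula, the map in (1) is onto and its kernel has exact associated graded complex. Lemma 2.5(2) proves (1). The degree zero part of the filtration gives (2).

Finally, $1_\nu\mathcal Q$ is spanned by tensor products of elements (4.1) of degree zero. If all $k_j=0$, such a product lies in $\mathcal S$. Otherwise it is a relative trace from a refinement $\kappa$ of $\nu$ with a part $1$, so it lies in $\mathcal S1_\kappa\mathcal Q$. This proves (3). ∎

## 5. The derived equivalence

**Theorem 5.1.** *The functor $\Phi:D^b(\mathcal Q)\to\mathrm{MF}(\mathcal A,W)$ is an equivalence.*

*Proof.* **Step 1: full faithfulness on projectives.** Since $\mathcal A$ is projective over $\mathcal S$,
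$$\mathrm{Ext}^j_{\mathcal A}(\Phi(1_\lambda\mathcal Q),{\textstyle\bigwedge^\mu})=\mathrm{Ext}^j_{\mathcal S}(1_\lambda\mathcal Q,{\textstyle\bigwedge^\mu}).$$
This vanishes for $j>0$, by Proposition 4.2(2) and 2.3(b). By Proposition 4.2(1) and Lemma 2.5(1), the space $\mathrm{Hom}^*(\Phi(1_\lambda\mathcal Q),\Phi(1_\mu\mathcal Q))$ is therefore $\mathrm{Hom}_{\mathcal S}(1_\lambda\mathcal Q,\bigwedge^\mu)$, placed in degree zero.

The character $\prod_j\sum_k\mathsf e_k\mathsf h_{\lambda_j-k}$ of $1_\lambda\mathcal Q$ is fixed by $\omega$. So this space has dimension
$$\langle\operatorname{ch}1_\lambda\mathcal Q,\mathsf e_\mu\rangle=\langle\operatorname{ch}1_\lambda\mathcal Q,\mathsf h_\mu\rangle=\dim1_\lambda\mathcal Q1_\mu=\dim1_\mu\mathcal Q1_\lambda .$$

It remains to show that $\Phi$ is injective on $1_\mu\mathcal Q1_\lambda$. Suppose $g\in x_\mu\mathcal H^c\cap\mathcal H^cx_\lambda$ induces the zero map $1_\lambda\mathcal Q\to\bigwedge^\mu$. In weight $(1^r)$ this says $\tau(g\mathcal H^c)=0$. Hence $g=0$ by (2.4). Thus $\Phi$ is fully faithful on bounded complexes of projectives.

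**Step 2: full faithfulness.** There are only finitely many simple supermodules. So Lemma 2.5(1) gives two bounds, both uniform in the supermodule $L$:

- (i) for fixed $F$, $\mathrm{Hom}^i(\Phi L,F)=0$ for $i\ll0$;
- (ii) $\mathrm{Hom}^i(\Phi\mathcal Q,\Phi L)=0$ for $|i|\gg0$, because $\Phi\mathcal Q$ is isomorphic to a finite-dimensional factorization.

Truncating a projective resolution of $L$ gives a triangle $L_m[m]\to P^\bullet\to L$. Here $P^\bullet$ is a bounded complex of projectives, $L_m$ is a supermodule, and $m$ is as large as we please.

By (ii), Step 1 extends to a projective first argument and an arbitrary second argument. By (i), it then extends to an arbitrary first argument. Supermodules generate $D^b(\mathcal Q)$, so $\Phi$ is fully faithful.

**Step 3: essential surjectivity.** Put $H^i(F)=\mathrm{Hom}^i(\Phi\mathcal Q,F)$. This is a $\mathcal Q$-supermodule, and $H^*(F)$ is finite-dimensional. If $H^*(F)=0$, then $F=0$, by Proposition 4.2(1), 2.3(a) and Lemma 2.5(3).

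We claim that for every $m$ there is a bounded complex of projectives $P^\bullet$ in degrees $\ge m$, with a map $\Phi P^\bullet\to F$ whose cone $C$ satisfies $H^i(C)=0$ for $i\ge m$. For large $m$, take $P^\bullet=0$.

To pass from $m$ to $m-1$, choose a projective $P$ and a map $\Phi P[1-m]\to C$ that is onto on $H^{m-1}$. Let $C'$ be its cone. The fibre of $F\to C'$ is an extension of $\Phi P[1-m]$ by $\Phi P^\bullet$. By full faithfulness it comes from a complex of the required form. This proves the claim.

Using (i), choose $m$ so that $\mathrm{Hom}^i(\Phi L,F)=0$ for all $i\le m$ and all supermodules $L$. Then $\Phi P^\bullet\to F$ vanishes on $\Phi H^m(P^\bullet)[-m]$. So it factors through the image under $\Phi$ of the canonical truncation of $P^\bullet$ to degrees $>m$. The resulting map is an isomorphism on every $H^i$, hence is an isomorphism. ∎

## 6. Standard objects and their characters

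Let $\mu=\lambda'$ be maximal in a lower set $\Omega$. By Theorem 3.3,
$$j_\lambda E=\mathrm{Hom}_{R_\lambda}(\mathcal A_\Omega1_\mu,E)$$
is exact in $E$ and independent of $\Omega$. It defines a functor $\mathrm{MF}(R_\lambda,W_\lambda)\to\mathrm{MF}(\mathcal A,W)$. All weights of $j_\lambda E$ are $\le\mu$, and $(j_\lambda E)1_\mu=E$.

**Lemma 6.1.** *For each lower set $\Omega$, the category $\mathrm{MF}(\mathcal A_\Omega,W)$ embeds fully faithfully in $\mathrm{MF}(\mathcal A,W)$. It is generated by the images of the $j_\lambda$ with $\lambda'\in\Omega$. If a factorization $F$ has no weight $>\lambda'$, then*
$$\mathrm{Hom}^*(F,j_\lambda E)\cong\mathrm{Hom}^*(F1_{\lambda'},E).\tag{6.1}$$
*In particular, $j_\lambda$ is fully faithful.*

*Proof.* For the first assertion, take a source that is projective over $\mathcal A_\Omega$. By Theorem 3.3(4) and Lemma 2.5(1), morphisms are then computed in both categories by the same Hom complex.

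Let $\mu=\lambda'$ be maximal in $\Omega$. Over $\mathcal A_\Omega$, the exact functor $j_\lambda$ is right adjoint to the exact functor $F\mapsto F1_\mu$. This gives (6.1), on taking $\Omega$ generated by $\mu$ and the weights of $F$. The kernel and cokernel of the unit $F\to j_\lambda(F1_\mu)$ are factorizations over $\mathcal A_{\Omega\setminus\{\mu\}}$. Generation follows by induction. ∎

The next lemma explains where strict partitions come from.

**Lemma 6.2.** *If $\lambda$ is not $e$-strict, then $\mathrm{MF}(R_\lambda,W_\lambda)=0$. Otherwise this category is generated by a factorization $E_\lambda=\mathsf u_\lambda\otimes R_\lambda$, where $\mathsf u_\lambda$ lies in degree zero and has dimension $2^{\lceil h(\lambda)/2\rceil}$. The space $\mathrm{Hom}^*(\Bbbk,E_\lambda)$ has the same dimension as $\mathsf u_\lambda$ and lies in degree $-s(\lambda)$, where $s(\lambda)=\sum_k\binom{m_k}2$.*

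*Proof.* The ring $R=R_\lambda$ is polynomial in the elementary symmetric functions $\theta_{k,i}=\mathsf e_i(z_c:\lambda_c=k)$, $1\le i\le m_k$. In these coordinates
$$W_\lambda=-\sum_k[\![k]\!]_{q^{-2}}(\theta_{k,1}^2-2\theta_{k,2}),$$
with $\theta_{k,i}=0$ for $i>m_k$.

After removing contractible summands, any nonzero object is a free factorization $E$ with $dE\subseteq ER_{>0}$. Let $E_{\min}$ be its component of lowest degree. Then $dE_{\min}\subseteq E_{\min}R_1$. So $W_\lambda$ must be a quadratic form in the $\theta_{k,1}$. Since $2\ne0$, this happens exactly when $\lambda$ is $e$-strict, and the form then has rank $h(\lambda)$.

On $E_{\min}\otimes R$ write $d=\sum_k\gamma_k\otimes\theta_{k,1}$. The $\gamma_k$ make $E_{\min}$ a supermodule over the Clifford superalgebra of this form. Up to parity, that superalgebra has one simple supermodule $\mathsf u_\lambda$. It has the stated dimension and is killed by the $\gamma_k$ with $e\mid k$. Induction on the rank of $E$ shows that $E_\lambda=\mathsf u_\lambda\otimes R$ generates.

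Finally, $\mathrm{Ext}^\bullet_R(\Bbbk,R)$ is one-dimensional, of total degree $\sum_{k,i}(1-i)=-s(\lambda)$. Apply Lemma 2.5(1). ∎

For an $e$-strict partition $\lambda$ of $r$, define
$$\Delta(\lambda)=\Phi^{-1}\big(j_\lambda E_\lambda[-s(\lambda)]\big).$$

**Theorem 6.3.** *Part (2) of the Main Theorem holds for $\mathcal Q$. Moreover, for any lower set $\Theta$, the $\Delta(\lambda)$ and the $L(\lambda)$ with $\lambda\in\Theta$ generate the same subcategory of $D^b(\mathcal Q)$.*

*Proof.* Generation, the vanishing of $\mathrm{Hom}^*$ and the description of the strata follow from Lemmas 6.1 and 6.2, since conjugation reverses dominance.

By Proposition 4.2(1),
$$H^*(\Delta(\lambda))1_\nu=\mathrm{Hom}^*({\textstyle\bigwedge^\nu},j_\lambda E_\lambda[-s(\lambda)]).$$
By (6.1) and 2.3(a), this vanishes unless $\nu\le\lambda$. For $\nu=\lambda$ it lies in degree zero and has dimension $\dim\mathsf u_\lambda$. So $H^0\Delta(\lambda)$ has a composition factor $L(\lambda)$ of highest weight $\lambda$.

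The classes of the $\Delta(\lambda)$ span the Grothendieck group modulo parity change. Hence there are no further simple supermodules. Each $[L(\lambda)]$ is an integral combination of the $[\Delta(\nu)]$. By triangularity, $L(\lambda)$ therefore occurs exactly once in $H^*\Delta(\lambda)$. The assertion about $\Theta$ follows by induction.

It follows that $\mathrm{Hom}^*(\Delta(\lambda),L(\nu))=0$ for $\nu<\lambda$. So every simple quotient of the top cohomology of $\Delta(\lambda)$ is $L(\lambda)$, up to parity. Hence the top degree is zero and the head of $H^0\Delta(\lambda)$ is simple.

It remains to compute the character. For an $\mathcal S$-module $M$, the graded character of $M\otimes_{\mathcal S}\mathcal A$ is $(\operatorname{ch}M)[\mathbf x/(1-t)]$. Indeed, this holds for $M=1_\nu\mathcal S$ by (2.6), and these modules span the Grothendieck group.

For a projective factorization $F$, the Euler character $\chi(F)$ of the bounded complex $F\otimes_{\mathcal A}\mathcal S$ is a homotopy invariant. Passing to finite projective resolutions, we obtain an additive invariant on $\mathrm{MF}(\mathcal A,W)$, given for every $F$ by
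$$\chi(F)=(\operatorname{ch}_tF)[\mathbf x(1-t)]\,\big|_{t=-1}.$$
It satisfies $\chi(\Phi L)=\operatorname{ch}L$.

By Theorem 3.3(2), $\operatorname{ch}_t(j_\lambda E_\lambda)=\dim\mathsf u_\lambda\cdot\Psi_{\lambda'}(\mathbf x;t^{-1})/b_\lambda(t)$. Since $1-t=-t(1-t^{-1})$, formula (3.3) gives
$$\Psi_{\lambda'}[\mathbf x(1-t);t^{-1}]=(-t)^r\,b_\lambda(t^{-1})\,P_\lambda(\mathbf x;t^{-1}).$$
The ratio $b_\lambda(t^{-1})/b_\lambda(t)=\prod_{k,i}(-t^{-i})$ equals $(-1)^{s(\lambda)}$ at $t=-1$. The shift in the definition of $\Delta(\lambda)$ cancels this sign. ∎

## 7. Frobenius twists and the tensor product theorem

Assume $e<\infty$. We keep $N$ fixed and indicate the degree, always at most $N$, by a subscript. In this section isomorphisms are taken up to parity.

If $r=a+b$, then $\mathbb T^c_r=\mathbb T^c_a\otimes\mathbb T^c_b$ over $\mathcal H^c_a\otimes\mathcal H^c_b$. The resulting embedding $\mathcal Q_r\subseteq\mathcal Q_a\otimes\mathcal Q_b$ defines the tensor product of supermodules. It extends the tensor product of $\mathcal S$-modules.

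**Proposition 7.1.** *Let $\bar{\mathcal Q}_r$ be the quotient of $\mathcal Q_r$ by the idempotents $1_\kappa$ such that $\kappa$ has a part $1$. If $\ell\nmid r$, then $\bar{\mathcal Q}_r=0$. If $r=\ell m$, then $\mathrm{Fr}$ induces an isomorphism $\bar{\mathcal Q}_r\cong S(N,m)$.*

*Proof.* Let $k\ge2$ with $\ell\nmid k$. We claim that the identity of weight $(k)$ factors through $(1,k-1)$ or through $(1,1,k-2)$.

Splitting to $(1,k-1)$ and merging gives the scalar $[\![k]\!]_q$. This is nonzero unless $q=-1$ and $k$ is even. In that case, passing through $(2,k-2)$ gives the Gaussian binomial $k/2\ne0$. Moreover (2.3) yields
$$x_{(2)}c_1c_2x_{(2)}=(1-q)x_{(2)},\tag{7.1}$$
so the identity of $(2)$ factors through $(1,1)$. This proves the claim.

By the claim and Proposition 4.2(3), $\bar{\mathcal Q}_r$ is a quotient of
$$\bar{\mathcal S}=\mathcal S/(1_\nu:\ \nu\notin\ell\,\mathbb N^N).$$
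This is zero unless $r=\ell m$. The double coset basis element of $\mathcal S$ indexed by a matrix factors through the composition formed by the nonzero entries of that matrix. So $\bar{\mathcal S}$ is spanned by the matrices divisible by $\ell$. Comparing dimensions shows that $\mathrm{Fr}:\bar{\mathcal S}\to S(N,m)$ is an isomorphism.

Next we show that $\bar{\mathcal Q}_\ell\ne0$. By the claim and induction, the identity of any weight with all parts $<\ell$ factors through $(1^\ell)$. So it suffices to show that $x=x_{(\ell)}$ does not lie in $x\mathcal H^cx$. By (2.1), the even part of $x\mathcal H^cx$ is spanned by the elements $xc_{[2j]}x$. For an indeterminate $q$, (7.1) gives
$$x\,c_{[2j]}\,x=(1-q)^j\,\frac{[\![1]\!]_q[\![2]\!]_q\cdots[\![\ell]\!]_q}{(1+q)^j}\;x .$$
The coefficient lies in $\mathbb Z[q]$, so the identity specializes. If $q\ne-1$, the coefficient vanishes because $[\![\ell]\!]_q=0$. If $q=-1$, then $\ell=2e$, and the coefficient has the factor $[\![e]\!]_{q^2}=0$. Thus $\bar{\mathcal Q}_\ell\ne0$.

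Since $S(N,1)$ is simple, $\bar{\mathcal Q}_\ell=S(N,1)$. Its natural module has an $m$-th tensor power, which is a $\bar{\mathcal Q}_{\ell m}$-module. By 2.3(c), the algebra $\bar{\mathcal S}=S(N,m)$ acts faithfully on that tensor power. Hence $\bar{\mathcal S}\to\bar{\mathcal Q}_{\ell m}$ is injective. ∎

For an $S(N,m)$-module $M$, let $M^{[1]}$ be its pullback to $\mathcal Q_{\ell m}$.

**Lemma 7.2.** *Let $\alpha,\beta$ be compositions of $a,b$, and let $(\alpha,\beta)$ be the concatenation of their parts. Then*
$$1_\alpha\mathcal Q_a\otimes1_\beta\mathcal Q_b\cong1_{(\alpha,\beta)}\mathcal Q_r,\qquad \mathcal Q_a1_\alpha\otimes\mathcal Q_b1_\beta\cong\mathcal Q_r1_{(\alpha,\beta)} .$$
*Hence, if $L'$ and $L''$ are simple with $L'1_\alpha\ne0$ and $L''1_\beta\ne0$, then every simple quotient and every simple submodule of $L'\otimes L''$ has the weight $(\alpha,\beta)$.*

*Proof.* Both sides of the first isomorphism are the $\mathcal H_\alpha\otimes\mathcal H_\beta$-invariants of $\mathbb T^c_r$.

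For the second, let $\phi$ be the composite of $\tau$ with the standard symmetrizing trace of $\mathcal H$. It is nondegenerate by (2.4). We have $x_\nu T_i^\#=-x_\nu$ for $T_i\in\mathcal H_\nu$. So $g\mapsto\phi(\,\cdot\,g)$ embeds $\mathcal H^cx_\nu$ in the space of functionals $f$ on $\mathcal H^c$ satisfying
$$f(T_iu)=-f(u)\qquad(T_i\in\mathcal H_\nu).$$
By dimension, this embedding is onto. Therefore $\mathcal Q1_\nu=\mathrm{Hom}_{\mathcal H^c}(\mathbb T^c,\mathcal H^cx_\nu)$ is the space of functionals on $\mathbb T^c$ with the same property. This description is compatible with tensor products.

The last assertion follows by applying the first isomorphism to $L'\otimes L''$ and the second to its dual. ∎

**Theorem 7.3.** *If $\lambda^0$ is restricted and $\mu$ is a partition, then $L(\lambda^0+\ell\mu)\cong L(\lambda^0)\otimes L_{GL_N}(\mu)^{[1]}$.*

*Proof.* Call a simple $\mathcal Q_a$-supermodule *primitive* if it has the weight $(1^a)$. The trivial module of degree zero is primitive.

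Let $M$ be a simple $S(N,m)$-module, and put $b=\ell m$. Let $\epsilon\in\mathcal Q_r$ be the sum of the $1_\nu$ with $\nu_1=\dots=\nu_a=1$. Let $\epsilon'\in\mathcal Q_b$ be the sum of those with $\nu_1=\dots=\nu_a=0$. The weights of $M^{[1]}$ are divisible by $\ell\ge2$. So for every $\mathcal Q_a$-supermodule $L'$,
$$(L'\otimes M^{[1]})\epsilon=L'1_{(1^a)}\otimes M^{[1]}\epsilon'.\tag{7.2}$$

*If $L'$ is primitive, then $L'\otimes M^{[1]}$ is simple.* The module $\mathbb T^c_r\epsilon$ is induced from $\mathbb T^c_a1_{(1^a)}\otimes\mathbb T^c_b\epsilon'$. So $\epsilon\mathcal Q_r\epsilon$ contains $1_{(1^a)}\mathcal Q_a1_{(1^a)}\otimes\epsilon'\mathcal Q_b\epsilon'$, which acts on (7.2) factor by factor. Both factors are simple, and the second is absolutely simple of a single parity. Hence (7.2) is simple.

Thus exactly one composition factor of $L'\otimes M^{[1]}$ is not killed by $\epsilon$. By Lemma 7.2, this factor is both the head and the socle. So $L'\otimes M^{[1]}$ is simple.

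*Every simple $L$ has this form.* Use induction on $r$. If no weight of $L$ has a part $1$, then $L=M^{[1]}$ by Proposition 7.1. Otherwise, by Lemma 7.2, $L$ is a quotient of $1_{(1)}\mathcal Q_1\otimes L''$ for some simple $L''$ of degree $r-1$. Apply the induction hypothesis to $L''$. With Lemma 7.2, it shows that $L$ is a quotient of $1_{(1^a)}\mathcal Q_a\otimes M^{[1]}$ for some $a$ and some simple $M$.

Then $L\epsilon\ne0$, and $L$ is a quotient of $L'\otimes M^{[1]}$ for a composition factor $L'$ of $1_{(1^a)}\mathcal Q_a$. By (7.2), $L'$ is primitive. So $L\cong L'\otimes M^{[1]}$.

Finally, an $e$-strict partition is restricted exactly when it cannot be written as $\kappa+\ell\rho$ with $\kappa$ $e$-strict and $\rho$ a nonzero partition. Highest weights add under tensor products. So the decomposition just proved forces $L(\lambda^0)$ to be primitive. Hence $L(\lambda^0)\otimes L_{GL_N}(\mu)^{[1]}$ is simple, and its highest weight is $\lambda^0+\ell\mu$. ∎

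## 8. Completing the proof of the Main Theorem

Let $\Theta$ be the lower set of partitions of $r$ with more than $n$ parts. Then $L(\lambda)\varepsilon_n=0$ exactly when $\lambda\in\Theta$. Let $\mathcal D_\Theta\subseteq D^b(\mathcal Q)$ be the subcategory generated by these simple supermodules.

The bounded derived category of a Serre quotient is the quotient by the complexes with cohomology in the Serre subcategory [Mi, Theorem 3.2]. So multiplication by $\varepsilon_n$ identifies $D^b(\mathcal Q_q(n,r))$ with $D^b(\mathcal Q)/\mathcal D_\Theta$.

Let $\mathcal D_n$ be generated by the $\Delta(\lambda)$ with $\lambda\in\mathcal P_e(n,r)$. By Theorem 6.3, $\mathcal D_n$ and $\mathcal D_\Theta$ together generate $D^b(\mathcal Q)$, and $\mathrm{Hom}^*(\mathcal D_n,\mathcal D_\Theta)=0$. Therefore $\mathcal D_n\to D^b(\mathcal Q_q(n,r))$ is an equivalence.

**Part (1).** We have $\mathcal A^{[n]}=\mathcal A_\Omega$ for $\Omega=\{\mu:\mu_1\le n\}$. By Lemmas 6.1 and 6.2, $\Phi$ identifies $\mathcal D_n$ with $\mathrm{MF}(\mathcal A^{[n]},W)$. For $\nu\in\Lambda(n,r)$, the module $\bigwedge^\nu$ is an $\mathcal A^{[n]}$-module. By Proposition 4.2(1), it corresponds to $1_\nu\mathcal Q\varepsilon_n$.

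**Part (2).** Take the objects $\Delta(\lambda)\varepsilon_n$ and $L(\lambda)\varepsilon_n$, and apply Theorem 6.3. The head remains simple, because $H^0\Delta(\lambda)$ is generated by any nonzero homogeneous vector of weight $\lambda$, and so is its truncation.

**Part (3).** Finite generation follows from (1) and Lemma 2.5(1).

Since $\bigwedge$ is finite-dimensional, $\mathrm{Ext}^*(L,\mathcal Q_q(n,r))$ is finite-dimensional for every simple $L$. This gives finite injective dimension on the right. The anti-automorphism $T_a\mapsto T_{r-a}$, $c_i\mapsto c_{r+1-i}$ of $\mathcal H^c$ induces one of $\mathcal Q_q(n,r)$, which gives it on the left.

The supermodules generate $D^b$, and so do the $\Delta(\lambda)$. Also, the $Z$-support of $\mathrm{Hom}^*(\Delta(\lambda),F)$ lies in that of $\mathrm{Hom}^*(\Delta(\lambda),\Delta(\lambda))$. So the largest Krull dimension is attained on one of the spaces $\mathrm{Hom}^*(E_\lambda,E_\lambda)$ with $\lambda\in\mathcal P_e(n,r)$.

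Write $E_\lambda=E'\otimes R^0$, where $R^0=\Bbbk[\theta_{k,i}:e\mid k]$ and $E'$ factorizes a nondegenerate quadratic form in the remaining variables. Differentiating $d^2=W_\lambda$ shows that each of those variables acts null-homotopically on $E'$. Hence $\mathrm{Hom}^*(E',E')$ is finite-dimensional, and it is nonzero because $E_\lambda\neq0$. So
$$\mathrm{Hom}^*(E_\lambda,E_\lambda)=\mathrm{Hom}^*(E',E')\otimes R^0$$
has the growth of $R^0$. The number of variables of $R^0$ is the number of parts of $\lambda$ divisible by $e$.

**Part (4).** Truncation by $\varepsilon_n$ commutes with tensor products and with $\mathrm{Fr}$. Apply it to Proposition 7.1 and Theorem 7.3. ∎
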